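# A grid theorem for perfect matching width in all graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Giannopoulou, Kreutzer and Wiederrecht characterised the matching-minor-closed classes of bipartite graphs that have bounded perfect matching width. We remove the bipartiteness assumption. One further family of obstructions appears: planar cubic bipartite graphs with one colour class replaced by triangles. These graphs refute Norine's Matching Grid Conjecture as stated. We prove that the conjecture becomes true when suitable odd sets may also be contracted.

## 1. Introduction

Let $G$ be a graph with a perfect matching. The *porosity* of $U\subseteq V(G)$ is the largest number of edges that a perfect matching has in the cut $\delta(U)$. The *perfect matching width* $\operatorname{pmw}(G)$ is the least $w$ such that $V(G)$ is the leaf set of a cubic tree in which every edge splits off a set of porosity at most $w$.

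A subgraph is *conformal* if deleting its vertices leaves a graph with a perfect matching. A *matching minor* is obtained from a conformal subgraph by bicontractions, each of which contracts both edges at a vertex of degree two. A *bisubdivision* replaces edges by paths of odd length. We write $\boxplus_t$ for the $2t\times2t$ grid.

**Previous results.** Norine [18] conjectured that every graph of sufficiently large perfect matching width has $\boxplus_t$ as a matching minor. Hatzel, Rabinovich and Wiederrecht [11] derived the bipartite case from the Directed Grid Theorem [13]. Giannopoulou, Kreutzer and Wiederrecht [9] then proved that a matching-minor-closed class of bipartite graphs has bounded width if and only if it excludes a planar bipartite matching covered graph.

Later work improved the bounds. The relation with directed treewidth is linear [4], the Directed Grid Theorem has an elementary bound [10], and a polynomial bound has been announced [5]. The resulting grid theorems for perfect matching width all require bipartiteness. The general case is listed as open in [1].

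**New results.** Call a connected simple planar cubic bipartite graph with a specified colour class a *pattern*. For a pattern $B$, let $B^\triangle$ be the cubic graph obtained by replacing every vertex of that class by a triangle.

**Theorem 1.** For every pattern $B$ there is $c_B$ such that every graph $G$ with a perfect matching and $\operatorname{pmw}(G)>c_B$ contains a conformal bisubdivision of $B$ or of $B^\triangle$.

**Corollary 2.** A matching-minor-closed class of graphs with perfect matchings has bounded perfect matching width if and only if, for some pattern $B$, it contains neither $B$ nor $B^\triangle$.

Both outcomes are needed. Bipartite graphs contain no $B^\triangle$, and the following disproves Norine's conjecture.

**Proposition 3.** The graphs $B^\triangle$ have unbounded perfect matching width, and none has the $4\times4$ grid as a matching minor.

Call $F$ a *weak minor* of $G$ if there are disjoint finite odd *branch sets* $U_v\subseteq V(G)$, for $v\in V(F)$, such that:

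- $G-\bigcup_vU_v$ has a perfect matching;
- each edge $uv$ of $F$ is represented by its own edge $pq$ of $G$, with $p\in U_u$ and $q\in U_v$, such that $G[U_u]-p$ and $G[U_v]-q$ have perfect matchings.

This relation is transitive and includes matching minors. It is closely related to contraction of separating cuts [17]. Most of the paper proves the following.

**Theorem 4.** For every $t$, the graphs with a perfect matching and no $\boxplus_t$ weak minor have bounded perfect matching width.

Sections 3 and 4 reduce Theorem 4 to 17-regular graphs. Sections 5–8 treat these through local limits of minimal counterexamples. Section 9 deduces the other results. The proof uses compactness and gives no explicit value of $c_B$.

## 2. Conventions and quoted results

Graphs may have parallel edges, and infinite graphs are locally finite. A *line* is a two-way infinite path. A vertex set is *$M$-closed* if it is a union of edges of the matching $M$. Unless stated otherwise, finite alternating paths begin and end with matching edges. *Switching* along an alternating path, cycle or line means taking the symmetric difference with it.

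A *$d$-graph* is a finite $d$-regular graph with $|\delta(U)|\ge d$ for every odd set $U$. Put $\operatorname{def}(S)=|S|-\operatorname{odd}(G-S)$, where $\operatorname{odd}$ counts odd components.

We use standard facts about treewidth, the theorems of Tutte, Kőnig and Ramsey, and the following.

**(T1) The bipartite theory [9, 11].** Theorem 4 holds for bipartite graphs, even with matching minors. Every planar bipartite matching covered graph is a matching minor of some $\boxplus_t$.

For a bipartite graph $G$ with perfect matching $M$, the width of $G$ and the directed treewidth of its $M$-direction bound each other. Hence, if $G'$ arises by deleting the ends of $j$ edges of $M$, then $\operatorname{pmw}(G)$ is bounded in terms of $j$ and $\operatorname{pmw}(G')$.

**(T2) Edmonds' theorems [16].** A vector $x\ge0$ is the mean of a random perfect matching if and only if $x(\delta(v))=1$ for every vertex $v$ and $x(\delta(U))\ge1$ for every odd $U$. In a $d$-graph this holds for $x\equiv1/d$.

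If a matching $M$ misses only $v$, there is a set $A$ such that $G-A$ has $|A|+1$ odd components, all of whose vertices are reached from $v$ by alternating paths of even length. The other components of $G-A$ are $M$-closed.

**(T3) Little [14].** Any two edges of a matching covered graph lie on a conformal even cycle.

**(T4) Path-matchings [7, 8].** Let $G$ have a perfect matching and Tutte matrix $\mathbf T$, and put $\rho(X,Y)=\operatorname{rank}\mathbf T^{-1}[X,Y]$. Then
$$\rho(X,Y)=\min_S\bigl(|S|-\#\{\text{odd components of }G-S\text{ avoiding }X\cup Y\}\bigr),$$
over all $S$ such that no component of $G-S$ meets both $X$ and $Y$. This is the Cunningham–Geelen formula combined with the identity
$$\rho(X,Y)=\operatorname{rank}\mathbf T[V\setminus Y,V\setminus X]+|X|+|Y|-|V|.$$
If $X,Y$ are disjoint and $\rho(X,Y)=|X|=|Y|$, there are $|X|$ disjoint $X$–$Y$ paths whose union is conformal.

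Further quoted results are stated where they are used.

## 3. Focused graphs

Fix a perfect matching $M$ of $G$. Given $S$, choose for each odd component of $G-S$ one $M$-edge leaving it, called its *base edge*. The other $M$-edges meeting $S$ are *spare*. There are at most $\operatorname{def}(S)$ spare edges. For every component $C$ of $G-S$:

> $(*)$ An alternating path that avoids the spare edges and the base edge of $C$, if there is one, cannot leave $C$ and return.

Indeed, after leaving $C$, such a path always enters $S$ by an edge outside $M$ and leaves $S$ by a base edge.

Call $G$ *$k$-focused* on a nonempty vertex set $W$ if, whenever $\operatorname{def}(S)\le k$, some component $\beta(S)$ of $G-S$ contains more than two thirds of $W$.

**Lemma 5.** For all $t,k$, the graphs that have no $\boxplus_t$ weak minor and are not $k$-focused on any set have bounded perfect matching width.

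*Proof.* A *hierarchy* on a set is a recursive splitting into two parts, down to single elements. We need a hierarchy on $V(G)$ whose sets have bounded porosity.

First let $\operatorname{def}(S)\le k$. Call the vertices of $S$ and the components of $G-S$ *pieces*. We construct a hierarchy on the pieces with porosity bounded in terms of $t,k$.

Call an odd component *good* if it meets no spare edge. Let $S'\subseteq S$ consist of the ends of the base edges of good components, so $|S\setminus S'|\le2k$. Form a bipartite graph $F$ on $S'$ and the good components: join $s$ to $C$ if $G[C]-v$ has a perfect matching for some neighbour $v\in C$ of $s$. Then $F$ is a weak minor of $G$ and has a perfect matching. Add $3k$ vertices to each side, each adjacent to the whole opposite side. The resulting graph $F^+$ has bounded width by (T1).

In any perfect matching of $G$, at most $k/2$ odd components are left by more than one edge. Hence at least $|S'|-3k$ of its edges correspond to a matching of $F$, which extends to a perfect matching of $F^+$. At most $5k$ further edges meet $S$. So a decomposition of $F^+$ gives the required hierarchy, with the remaining pieces inserted arbitrarily.

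Now call $(U,W)$ *guarded* if $U,W$ are disjoint and $M$-closed, and every alternating path in $G-W$ with both ends in $U$ stays in $U$. Every excursion of an alternating cycle from $U$ then uses an $M$-edge in $W$. Thus $U$ has porosity at most $|W|$.

Put $c=6k+12$. By induction on $|U|$, we construct a hierarchy on $U$ for every guarded pair with $|W|\le c-2$. Split one $M$-edge off $U$ and move it to $W$. Choose $S$ with $\operatorname{def}(S)\le k$ such that each component $C$ of $G-S$ contains at most $2c/3$ vertices of $W$. Intersect the hierarchy on the pieces with $U$. The resulting sets have bounded porosity.

Let $Z_C$ consist of the ends of the spare edges and of the base edge of $C$. By $(*)$, the pair
$$\bigl((U\cap C)\setminus Z_C,\ (W\cap C)\cup Z_C\bigr)$$
is guarded. Its second set has size at most $2c/3+2k+2=c-2$. Split off the vertices of $U\cap C\cap Z_C$ and apply induction. Starting from $(V(G),\emptyset)$ proves the lemma. ∎

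Let $G$ be $k$-focused. Define $r(X)$ as the minimum of
$$|S|-\#\{\text{odd components of }G-S,\text{ other than }\beta(S),\text{ that avoid }X\}$$
over all $S$ with $\operatorname{def}(S)\le k$ and $X\cap\beta(S)=\emptyset$. If there is no such $S$, put $r(X)=\infty$. The displayed quantity is at least $\operatorname{def}(S)$. The function $r$ is monotone, and $r(X)\le|X|$ when $|X|\le k$. Call $X$ *independent* if $r(X)=|X|\le k$.

**Lemma 6.**

(a) If $Y$ meets every $\beta(S)$, then $\rho(X,Y)\ge\min(r(X),k+1)$.

(b) $r(X_1\cup X_2)+r(X_1\cap X_2)\le r(X_1)+r(X_2)$ whenever the right side is at most $k$.

(c) If $X,Y$ are disjoint, $|X|=|Y|\geq 1$, and $X\cup Y$ is independent with $|X\cup Y|\le k/2$, then $\rho(X,Y)=|X|$.

(d) Let $X$ be independent with $2|X|+4\le k$, and put $\Lambda=\{u:r(X+u)=|X|\}$. Then $r(\Lambda)=|X|$. Every connected subgraph $Q$ of $G-\Lambda$ either has $r(V(Q))\le|X|+1$ or has an edge $uv$ with $X+u+v$ independent.

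*Proof.* (a) Take a minimiser $S$ in (T4), and suppose its value is at most $k$. Then $\beta(S)$ meets $Y$, so it avoids $X$ and is not counted. The value is therefore at least $r(X)$.

(b) Let $S_i$ attain $r(X_i)$, and put $Y=\beta(S_1)\cap\beta(S_2)$. This set contains more than a third of $W$, so (a) applies to it. Also $\rho(X_i,Y)\le r(X_i)$ by (T4). Now use submodularity of $\rho(\cdot,Y)$.

(c) By (b), $X$ and $Y$ are independent. Take a minimiser $S$ in (T4). If $\beta(S)$ meets $Y$ or $X$, its value is at least $r(X)$ or $r(Y)$, respectively. Otherwise its value is at least $r(X\cup Y)-1\ge|X|$.

(d) Repeated use of (b) gives $r(\Lambda)=|X|$. If $Q$ has no such edge, then $r(X+u)=r(X+u+v)=|X|+1$ for every edge $uv$ of $Q$. Apply (b) along a spanning tree. ∎

**Lemma 7.** For every $m$ and all sufficiently large $k$, a $k$-focused graph has an $M$-alternating path $P$ containing $m$ disjoint edges whose ends form an independent set.

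*Proof.* We adapt the construction of a path hitting a bramble, as in [20]. Call a nonempty $M$-closed set $C$ *lively* if, for every $M$-edge $v'v$ in $C$, taken in either order, more than two thirds of $W$ lies on alternating paths in $G[C]$ that begin $v',v$.

We claim that $\beta(S)$ contains a lively set whenever $2\operatorname{def}(S)+2\le k$. Add to $S$ the at most $\operatorname{def}(S)+1$ vertices of $\beta(S)$ that are matched out of it. This gives a set $S'$ with $\operatorname{def}(S')\le k$ such that $C=\beta(S')$ is $M$-closed and contained in $\beta(S)$. Among all such $S'$, choose one with $C$ minimal.

Given $v'v$, apply (T2) to $G[C]-v'$ to obtain a set $A$. Then $\operatorname{def}(S'\cup A\cup\{v'\})=\operatorname{def}(S')$. By minimality, $\beta(S'\cup A\cup\{v'\})$ is one of the odd components reached from $v$. This proves the claim.

Choose a longest alternating path $P$ that meets some lively set $C$ in exactly the ends of its last edge. Then $P$ meets every lively set $C'$. Otherwise we could extend it inside $C$ up to its first $M$-edge in $C'$.

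We now choose the edges greedily. Let $X$ be the set of ends chosen so far, and suppose that no further edge of $P$ can be added. Take $\Lambda$ from Lemma 6(d), let $S$ attain $r(\Lambda)$, and put $C=\beta(S)$. By $(*)$, the part of $P$ in $C$ is covered by at most $2|X|+3$ subpaths lying in $C$. By Lemma 6(b,d), $r(V(P)\cap C)$ is bounded in terms of $m$. Let $S_1$ attain it, and put $S_2=S\cup(S_1\cap C)$.

All but at most $2\operatorname{def}(S_1)+\operatorname{def}(S)+1$ vertices $s\in S_1\cap C$ have the following property: $s$ lies on the base edge of an odd component $K$ of $G-S_1$, and both $K+s$ and $(K+s)\cap C$ are $M$-closed. Then $K\cap C$ is odd and is a union of components of $G-S_2$. Hence
$$\operatorname{def}(S_2)\le2\operatorname{def}(S)+2\operatorname{def}(S_1)+2.$$
For large $k$, the component $\beta(S_2)$ therefore contains a lively set. But it lies in $C\cap\beta(S_1)$, which avoids $P$. This is a contradiction. ∎

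## 4. Reduction to regular graphs

Lemma 6(c) provides linkages but does not control which terminals they pair. The next lemma shows that two adaptively chosen linkages suffice to force large width. Its second round uses the incompatibility of binary and ternary trees found in [3].

**Lemma 8.** For every $c$ there are a path $L$ and disjoint sets $X_1,Y_1\subseteq V(L)$ of equal size with the following property. After any perfect matching between $X_1$ and $Y_1$ is added, one can choose disjoint nonempty sets $X_2,Y_2$ of equal size such that, after any perfect matching between these is added, every $U$ with $\frac13\le|U\cap X_2|/|X_2|\le\frac23$ has $|\delta(U)|>c$.

*Proof. First round.* Fix a large $h$. Define words, starting from the empty word $w_0$, by
$$w_j=(w_{j-1}\,+_j)^{a_j}(-_j)^{a_j},\qquad \lambda_j=|w_{j-1}|+1,\quad \tau_j=3h\lambda_j^2,\quad a_j=7h\tau_j .$$
The subscript of a letter is its *level*, and each block $(-_j)^{a_j}$ is a *$j$-run*. Let $L$ spell $w_h$, let $n=|w_h|$, and let $X_1,Y_1$ be the plus and minus positions.

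We claim that the graph after the first round has cutwidth at least $h$. Suppose instead that some vertex ordering has all prefix cuts smaller than $h$.

Call $s\in\{0,\dots,n-1\}$ *$j$-bad* if the window of $\tau_j$ vertices following the prefix of length $s$ overruns the end, contains a letter of level above $j$, or contains the earliest vertex of a $j$-run in the ordering. There are $n/|w_j|$ such runs and at most $4n/|w_j|$ letters of higher level. So at most $6\tau_jn/|w_j|<n/h$ values are $j$-bad. Choose $s$ that is bad for no $j$.

The $j$th window is the difference of two prefixes. It therefore consists of at most $h$ intervals of $L$, and its sum of signs is less than $2h$. If it contained no $-_j$, each interval would lie in a copy of $(w_{j-1}\,+_j)^{a_j}$. The sum would then be at least $\tau_j/\lambda_j-h\lambda_j\ge2h$.

So the window contains a $-_j$, and the prefix of length $s$ splits its run. This holds for all $h$ levels, so that prefix cuts at least $h$ edges. The claim follows.

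*Second round.* The present graph is subcubic, so it has large pathwidth. By [21], it contains a subdivision of any prescribed subcubic forest once $h$ is large enough.

For $b\in\{2,3\}$, take the complete $b$-ary tree of depth $e$ and attach to each leaf a path of $(6/b)^e$ marked vertices. Make the ternary tree subcubic by splitting its branching vertices. Embed subdivisions of the two trees disjointly. Let $X_2,Y_2$ be their marked sets, each of size $6^e$.

Let $D_b$ be the set of sums of at most $2c+1$ terms $\pm b^{-i}$ with $i\ge0$. Both sets are compact, and $D_2\cap D_3\subseteq\mathbb Z$.

Suppose $|\delta(U)|\le c$. On each tree, the indicator of $U$ is a constant plus a signed sum of at most $c$ indicators of subtrees. So the proportions of $X_2$ and $Y_2$ in $U$ are within $c2^{-e}$ of $D_2$ and $D_3$, respectively. The second matching forces these proportions to differ by at most $c6^{-e}$. For large $e$, the first therefore lies outside $[\frac13,\frac23]$. ∎

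A *marked $d$-graph* is a triple $(H,M,g)$, where $M$ is a perfect matching of $H$, deleting the edges of $M$ leaves a $(d-1)$-graph, and $g\in M$. It is *$t$-free* if $H-V(g)$ has no $\boxplus_t$ weak minor.

**Proposition 9.** If Theorem 4 fails for $t$, there are $t$-free marked 17-graphs of arbitrarily large treewidth.

*Proof.* Take $L$ from Lemma 8. By Lemmas 5 and 7, some graph $G$ without a $\boxplus_t$ weak minor has an $M$-alternating path $P$ with as many disjoint *terminal* edges as we need, whose ends form an independent set. Assign terminals to four successive disjoint subpaths of $P$, called *zones*:

1. one *main* terminal for each vertex of $L$, in order, with four further terminals between consecutive main ones; the further terminals form $X_3$;
2. a set $X_4$ of four terminals;
3. a set $Y_3$ with $|Y_3|=|X_3|$;
4. a set $Y_4$ of four terminals.

For disjoint terminal sets $X_i,Y_i$ of equal size, Lemma 6(c) and (T4) give conformal disjoint paths from $V(X_i)$ to $V(Y_i)$. Add the edges of $X_i\cup Y_i$ and two copies of a perfect matching of the remaining vertices. This gives a spanning 2-regular multigraph $y_i$ with
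$$y_i(\delta(U))\ge\bigl||U\cap V(X_i)|-|U\cap V(Y_i)|\bigr|.$$
Each odd cycle of $y_i$ contains terminals from both $X_i$ and $Y_i$. Taking alternate paths on each cycle pairs $X_i$ bijectively with $Y_i$.

Use these pairings to play the two rounds of Lemma 8 on the main terminals, obtaining $y_1,y_2$. Construct $y_3,y_4$ as well. Close $P$ to a cycle $C$ with one new edge, and put $M'=M\triangle E(C)$. We claim that
$$H_0=4(M+M')+y_1+y_2+y_3+y_4$$
is a 16-graph.

Let $U$ be odd. Then $(M+M')(\delta(U))$ is even and positive. If it is at least 4, we are done. Otherwise $\delta(U)$ contains at most two edges of $C$, and we need $\sum_i y_i(\delta(U))\ge8$.

Each summand is even, so suppose that $y_i(\delta(U))=0$. Both $U$ and its complement then contain an odd cycle of $y_i$. Hence both contain terminals from $X_i$ and from $Y_i$.

- If $i=4$, the two cut edges of $C$ lie in zones 2 and 4. Zones 1 and 3 are on opposite sides, so $y_3(\delta(U))\ge8$.
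- If $i\le3$ and zone 3 meets both sides, the cut edges lie in zones 1 and 3. Then $y_4(\delta(U))\ge8$.
- Otherwise $i\le2$, and we may assume that $U$ avoids zone 3. It meets zone 1 in an interval containing two main terminals, and hence four terminals of $X_3$. So $y_3(\delta(U))\ge8$.

This proves the claim. Let $H=H_0+M$, and let $g$ be the first edge of $P$. Deleting $V(g)$ removes the new edge, so $(H,M,g)$ is $t$-free.

Represent each main terminal by one of its ends. The edges of the graph in Lemma 8 are then represented by edge-disjoint paths in $H$. So every cut of $H$ that is balanced on $X_2$ has more than $c$ edges. Since $H$ has degree 17, its treewidth tends to infinity with $c$. ∎

## 5. Grids from alternating lines

This section concerns an infinite graph $\Gamma$ with a perfect matching $N$. The construction is in the spirit of Halin's grid theorem.

Fix a family of disjoint *tracks*, each an $N$-closed alternating ray or line. A track has two *directions*, $a$ and $\bar a$. The *exit class* of $a$ is the colour class of the track that contains the heads of its $N$-edges in direction $a$.

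An *$a$-path* is a finite alternating path whose first edge lies on the track of $a$, is traversed in direction $a$, and precedes in that direction all other vertices of the path on this track. It is an *$(a,b)$-path* if its reverse is a $\bar b$-path.

Let $a,b$ be directions of different tracks $R,R'$. An *$(a,b)$-connector* is an $(a,b)$-path $Q_1eQ_2$ such that $e\notin N$, the path $Q_1$ meets no track except $R$, and $Q_2$ meets no track except $R'$.

Let $\operatorname{Reach}(a)$ be the set of vertices on $a$-paths.

**Lemma 10.**

(a) Suppose an $a$-path $Q$ meets another track $R'$. Then there are directions $a=a_0,\dots,a_s$, with $a_s$ on $R'$, such that $Q$ contains an $(a_{i-1},a_i)$-connector for each $i$. If $Q$ is an $(a,b)$-path with $b$ on $R'$, we may take $a_s=b$.

(b) An alternating cycle that meets $\operatorname{Reach}(a)$ lies in it. On an alternating path or line, the vertices outside $\operatorname{Reach}(a)$ are consecutive.

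*Proof.* (a) By stopping at the first $N$-edge on $R'$, it suffices to prove the second statement. Divide $Q$ into *visits*, which are maximal subpaths that begin and end on one track and meet no other, and the links between them.

Consider an intermediate visit, with first edge in direction $c$. If its last edge also has direction $c$, end the incoming connector at the first edge and start the outgoing connector at the last.

Otherwise take the $N$-edge of the visit that is earliest on the track in direction $c$. If $Q$ traverses it in direction $c$, start the outgoing connector there and end the incoming one at the first edge. If $Q$ traverses it in direction $\bar c$, end the incoming connector there and start the outgoing one at the last edge. In every case the two connectors use the same direction on this track.

(b) Let a finite alternating path or cycle $Q$ meet an $a$-path. Extend the latter backwards along its track until it starts before all vertices of $Q$ on that track, or at the origin of the track. Follow it to its first $N$-edge in $Q$, and then follow $Q$. This reaches an end of $Q$, or all of $Q$ if $Q$ is a cycle. ∎

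We need a convenient form of the grid. Give $\boxplus_t$ coordinates $0\le x,y<2t$, and colour a vertex black if $x+y$ is even. For $0\le i<2t$, the vertices with $x+y\in\{2i-1,2i\}$ form a path, ordered by $x-y$. Call it row $i$. The first $t$ rows have black ends, and the others have white ends.

Every remaining edge is a *rung* from a black vertex of some row $i$ to a white vertex of row $i+1$. The rungs between two rows occur in the same order on both. Hence all rungs have a linear order compatible with every row.

A *scaffold* consists of $2t$ disjoint properly two-coloured paths with these end colours, together with such rungs in this order. The rungs are placed sufficiently far from each other and from the ends, and may be paths of odd length. Cutting its rows into subpaths of odd order shows that a scaffold has $\boxplus_t$ as a weak minor, with colours preserved.

**Lemma 11.** For every $t$ there is $k$ with the following property. Take finitely many disjoint alternating lines of $\Gamma$, and split each at an edge outside $N$ into two tracks. Let $\mathcal T$ be the digraph on their directions with an arc $a\to b$ whenever there are infinitely many disjoint $(a,b)$-connectors. If a directed walk in $\mathcal T$ visits $k$ tracks, then $\boxplus_t$ is a weak minor of $\Gamma$.

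*Proof.* Note that $a\to b$ if and only if $\bar b\to\bar a$. Connectors for any sequence of arcs can be chosen successively, each much farther out on all tracks than the earlier ones.

*Step 1: connectors become edges.* Let $Q_1eQ_2$ be a connector with first vertex $p$. Let $J$ be the shortest segment of the first track that contains all vertices of $Q_1$ on it. Put $U=(V(J)\cup V(Q_1))-p$.

Consider $e$ and the two track edges leaving $U$. Deleting from $U$ the end of any one of these edges leaves a perfectly matchable set: use $N$, or switch it along $J$ or along $Q_1$. So $U$ can serve as a branch set. Doing the same at the other end turns the connector into an edge from the exit class of $a$ to that of $\bar b$.

We may thus replace $\Gamma$ by a weak minor consisting of the lines and infinitely many such edges for each arc. In this graph we may switch $N$ along any of the lines, shortening their tracks by one vertex. If directions are named by their exit classes, every arc of $\mathcal T$ remains valid. Switching exchanges which direction of a track points outwards.

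*Step 2: discarding a track.* Remove the track with directions $c,\bar c$ from the family, while keeping it in the graph. Keep the arcs among the other directions. For $a,b$ on distinct remaining tracks, add $a\to b$ and $\bar b\to\bar a$ in either of these cases:

1. $a\to c\to b$ or $a\to\bar c\to b$;
2. $a\to c$, $a\to\bar c$ and $\bar a\to b$.

The new arcs are valid however the lines have been switched. In case 1, join two connectors along the discarded track.

In case 2, name $c$ so that $a$ and $c$ both point outwards or both point inwards. In this direction, place connectors for $a\to c$, for $\bar a\to b$ and for $c\to\bar a$, in that order. Traverse the first, follow $c$ to the third and traverse it, then follow $\bar a$ back to the second and traverse it. The result is an $(a,b)$-connector.

Suppose there was a directed path between directions of two distinct remaining tracks. We claim that there still is one, using no additional tracks. Take a shortest path on the same tracks. Its visits to the discarded track can be removed by case 1, unless it contains a subpath such as $a\to c\to\bar a$. Then also $a\to\bar c\to\bar a$, so by minimality the path makes no other visit to that track. This subpath has a successor or a predecessor, and case 2 removes the visit.

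A directed path from $a$ to $b$ using only their two tracks implies the arc $a\to b$. So we may discard any set of tracks, and every walk between two remaining tracks that avoids the other remaining tracks becomes an arc.

*Step 3: a chain.* We find directions $a_1,\dots,a_{4t}$ on distinct tracks, with a walk from each $a_i$ to $a_{i+1}$ that avoids the other chosen tracks.

Suppose first that $\mathcal T$ has a directed path with $h=32t^2$ vertices. Each visited track determines an interval, from its first visit to its last. There are $4t$ of these intervals that are pairwise disjoint or have a common point. Their first visits give the required directions.

Otherwise the given walk meets fewer than $h$ strong components, so one of them meets at least $k/h$ tracks. Fix a root in that component and one direction on each of these tracks. Each such direction lies on a closed walk through the root of length less than $2h$. For large $k$, Turán's theorem gives $4t$ of them such that none of their closed walks meets the track of another. Join them through the root.

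Retain $2t$ directions that lie on distinct lines, and discard all other tracks. After renumbering we have arcs $a_0\to\dots\to a_{2t-1}$.

*Step 4: a scaffold.* Switch lines so that the first $t$ of these directions point inwards and the others point outwards. Colour their exit classes black. The first $t$ rays then begin with a black vertex, and the others begin with a white vertex.

Use Step 1 again to insert the rungs of a scaffold. As rows take long initial segments of odd order. The remainder of each ray has a perfect matching, and the rest of the graph is matched by the switched matching. So the scaffold is a weak minor of $\Gamma$. ∎

## 6. Minimal counterexamples

By Proposition 9, Theorem 4 follows from the next statement.

**Theorem 12.** For all $d\ge2$ and $t$, the $t$-free marked $d$-graphs have bounded treewidth.

Until the end of Section 8, suppose that this fails for fixed $d,t$. We begin with the finite-state replacement method, as used for example in [15].

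**Lemma 13.** There are a nondecreasing function $f$ and connected $t$-free marked $d$-graphs $(H_n,M,g)$ with $n$ vertices, for infinitely many $n$, with these properties.

- **(P1)** Every cut with $s$ edges has a side with at most $f(s)$ vertices.
- **(P2)** Every odd $U$ with $3\le|U|\le n-3$ has $|\delta(U)|\ge d+2$.
- **(P3)** For each $k$ there is $c$ such that the following holds for large $n$. If $A,A'$ are disjoint and all but at most $k$ of the edges meeting $A\cup A'$ join $A$ to $A'$, then $|A\cup A'|\le c$.
- **(P4)** For each $k$ there is $c$ such that, for large $n$, every $S$ with $\operatorname{def}(S)\le k$ leaves a component with at least $n-c$ vertices.

*Proof.* Large treewidth gives a large well-linked set. So for every $w$, some $t$-free marked $d$-graph has vertex weights $\mu(v)\in\{0,\dots,d\}$ of total $w$ satisfying
$$|\delta(U)|\ge\min\bigl(\mu(U),w-\mu(U)\bigr)\quad\text{for all }U.\tag{1}$$
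Choose one with the fewest vertices. Its order is at least $w/d$. It is connected, because components of weight zero can be deleted, with a new choice of $g$ if necessary.

*(P2).* By parity, a violation has $|\delta(U)|=d$. Its cut contains exactly one edge of $M$. By (1) we may assume $\mu(U)\le d$. Contract $U$, adding up its weights. If $g$ meets $U$, replace $g$ by the $M$-edge of the cut.

By (T2), each edge of $\delta(U)$ lies in a perfect matching that contains no other edge of this cut. So the contraction is a weak minor operation. If $g$ meets $U$, deleting the ends of the new marked edge leaves a conformal subgraph of the old $H-V(g)$. In both cases we obtain a smaller $t$-free marked $d$-graph satisfying (1).

*(P1).* Let $|\delta(U)|=s\ge1$ and $\mu(U)\le s$. Regard $U$ as a piece with $s$ labelled dangling edges. Being a $t$-free marked $d$-graph is expressible in counting monadic second-order logic with edge quantification. By Courcelle's theorem [6], such pieces fall into finitely many classes within which replacement preserves this property.

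Refine the classes by recording $\mu(U)$ and the following table. For each assignment of the dangling ends to the two sides of a cut, and each division of the weight of the piece, record the least number of its edges that are cut, capped at $2s$. The number of refined classes depends only on $s,d,t$.

Replacement within a class preserves (1). Indeed, a cut using fewer than $2s$ edges of the new piece can be imitated in the old piece. For any other cut, put the whole old piece on one side. This saves at least $s$ edges and changes the weights of the sides by at most $s$.

By minimality, $U$ is a smallest piece in its class. This proves (P1).

*(P3).* Otherwise, by (P1), $A\cup A'$ contains all but $O(1)$ vertices for infinitely many $n$. Delete the ends of $O(1)$ edges of $M$, including $g$, to obtain a bipartite graph. Add $O(1)$ edges to make it bipartite and $d$-regular.

In this graph, the porosity of a set is at least $1/d$ times the size of its cut. Every cubic tree has an edge with at least a third of the leaves on each side. So (P1) shows that the width tends to infinity.

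Now delete the ends of the $M$-edges that meet added edges. By (T1), the remaining graph has $\boxplus_t$ as a matching minor for large $n$. This contradicts $t$-freeness.

*(P4).* We may assume that no component has $n-1$ vertices. Count the edges from odd components to $S$ and use (P2). At most $dk/2$ odd components have more than one vertex. Hence all but boundedly many edges at $S$ lead to singleton components.

By (P3), $|S|$ is bounded. Every union of components therefore has a bounded cut, and (P1) gives the claim. ∎

**Lemma 14.** Let $\Gamma$ be a local limit of the $H_n$, rooted at vertices whose distance from $g$ tends to infinity.

(a) $\Gamma$ has no $\boxplus_t$ weak minor.

(b) For every $k$, some perfect matching of $\Gamma$ has $k$ disjoint alternating lines.

*Proof.* (a) Suppose otherwise. Let $X$ be the union of the branch sets, and let $N$ be a perfect matching of $\Gamma-X$. For large $n$, identify $X$ with its copy in $H_n$. It suffices to find a perfect matching of $H'=H_n-X-V(g)$.

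If there is none, Tutte's theorem gives $S$ such that $H'-S$ has at least $|S|+2$ odd components. Apply (P4) to $S\cup X\cup V(g)$. Some $|S|+1$ of these components have a union $A$ of bounded size, and no matching of $H'$ covers $A$.

Since $|A|$ is bounded, $A$ avoids four consecutive spheres of bounded radius around the root, lying beyond $X$. Cover the vertices of $A$ inside these spheres by their $N$-edges, and those outside by their $M$-edges. This is a matching of $H'$ covering $A$, a contradiction.

(b) Fix $K\ge4k+4$. By (P4), for large $n$ the graph $H_n$ is $K$-focused on its whole vertex set, and every set with finite $r$ has at most $c$ vertices.

Deleting at most $c$ vertices from a sufficiently large ball leaves a component with more than $c$ vertices. Thus Lemma 6(d) gives $k$ disjoint edges, within bounded distance of the root, whose ends form an independent set $X$.

Let $Y$ be the complement of a ball whose radius tends slowly to infinity. By Lemma 6(a), $\rho(X,Y)=2k$. By (T4), there are $2k$ disjoint $X$–$Y$ paths with conformal union.

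By compactness, $\Gamma$ has disjoint rays starting at $X$ whose complement has a perfect matching. The $k$ chosen edges join them into $k$ lines. Match each line along itself. ∎

The next lemma lets us check the conditions of (T2) on small sets only.

**Lemma 15.**

(a) Let $0<\eta<1$ and $\kappa=\eta/(d(d+2))$. Suppose that $x=y+z+(\eta/d)\mathbf 1$ has degree one at each vertex of $H_n$, where $y\ge0$ and $\|z\|_\infty\le\kappa$. Suppose also that
$$y(\delta(U))\ge1-\eta-\kappa|\delta(U)|$$
for every odd $U$ with $|U|\le f(\lceil(d+2)/\eta\rceil)$. Then $x$ is the mean of a random perfect matching.

(b) Every perfect matching $N$ of $H_n$ differs in $o(n)$ edges from a perfect matching containing $g$, uniformly in $N$.

*Proof.* (a) We have $x\ge y+(d+1)\kappa\mathbf 1$. So cuts with at least $(d+2)/\eta$ edges have weight at least one. Any other odd cut with at least three vertices on each side has, by (P1) and (P2), weight at least $1-\eta+d\kappa(d+2)=1$.

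(b) Fix $\eta<1/2$ and then a large $\ell$. Suppose $g\notin N$, and consider the cycle of $M\triangle N$ through $g$. If its length is at most $4\ell$, switch along it.

Otherwise, for $1\le i\le\ell$, switch $N$ along the arc with $4i-1$ edges centred at $g$. Let $y$ be $1-\eta$ times the average of these $\ell$ matchings. The deficits $b(v)=1-\eta-y(\delta(v))$ are nonnegative, are at most $1/\ell$, and sum to at most 2.

We need $z$ with degrees $b$ and $\|z\|_\infty\le\kappa$. By linear programming duality, it exists if
$$\sum_vb(v)\varphi(v)\le\kappa\sum_{uv\in E(H_n)}|\varphi(u)+\varphi(v)|$$
for every real function $\varphi$. By integrating over the level sets of $|\varphi|$, it suffices to consider nonzero $\varphi$ with values in $\{0,\pm1\}$.

If the right side is at least 2, the inequality holds. Otherwise (P3) bounds the support of $\varphi$ by a constant $c$ independent of $\ell$. The left side is then at most $c/\ell$, while connectivity makes the right side at least $\kappa$. So $z$ exists when $\ell$ is large.

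For odd $U$ we have $y(\delta(U))\ge1-\eta-|U|/\ell$, so (a) applies. The resulting random matching contains $g$ with probability at least $1-\eta$. On average it has at most $2\ell+\eta n$ edges outside $N$. Markov's inequality finishes the proof. ∎

## 7. Counting scattered ears

Let $M_0,M_1$ be perfect matchings of $H_n$ containing $g$. Let $C$ be the union of the cycles of $M_0\triangle M_1$. An *ear* is a path whose ends lie in $C$, which has no other vertex or edge in $C$, and whose edges lie alternately outside and inside $M_0$.

A family of disjoint ears is *$\ell$-scattered* if:

1. the ends of each ear have distance greater than $\ell$ in $C$;
2. no two ears have ends $u,v$ and $u',v'$ with $\operatorname{dist}_C(u,u')\le\ell$ and $\operatorname{dist}_C(v,v')\le\ell$.

**Lemma 16.** For all $b$ and $\alpha>0$ there is $\ell$ such that the following holds for large $n$. If all cycles of $C$ are longer than $\ell$, there is no $\ell$-scattered family of at least $\alpha n$ ears of length at most $b$.

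*Proof.* We show that such a family would give a bipartite weak minor with too many perfect matchings.

*An upper bound.* There is $c_0=c_0(t)$ such that a simple bipartite graph $F$ without a $\boxplus_t$ weak minor has at most $c_0^{|V(F)|/2}$ perfect matchings.

To see this, let $p$ bound the width as in (T1), and put $c_0=8p+8$. Suppose that every edge lies in a uniformly random perfect matching with probability less than $1/c_0$. Then $|V(F)|>2c_0$, and every decomposition has a set of size between $c_0/4$ and $c_0/2$. On average more than half of this set is matched outside it, so its porosity exceeds $p$. Hence some edge has probability at least $1/c_0$. Delete its ends and use induction.

*Parameters.* Suppose that a scattered family exists. Put $q=30$ and $\theta=1/(200q^2)$. Choose a small $\gamma>0$, then a large power of two $D$, and finally a large $\ell$. Set
$$h=\lceil\gamma D\rceil,\qquad\kappa=\frac1{qD},\qquad\eta=d(d+2)\kappa.$$
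We choose $\gamma$ so that $\eta(b+1+4h+bh)\le\theta$ for all large $D$.

*Samples.* Discard an ear containing $g$, if there is one. Orient each ear and properly two-colour $C$. Each ear end now belongs to one of four classes, according to its colour and whether it is a head or a tail.

Partition the cycles into paths, called *cells*, with between $h$ and $2h$ vertices. Assign a class to each cell, and keep the ears whose two ends have the classes of their cells. A random assignment shows that we can keep at least a sixteenth of the ears.

By Olson's theorem [19], any $sD$ elements of $(\mathbb Z/D)^s$ contain a nonempty subsequence with sum zero. So, after discarding at most $4Dn/\ell$ further ears, the number of ends of each class on each cycle is divisible by $D$. There remain $D\nu\ge\alpha n/20$ ears, for some integer $\nu$.

On each cycle, divide the ends of each class into *groups* of $D$ consecutive ends. Split cells at group boundaries, so that each cell contains ends from at most one group. There are now at most $c_1\nu$ cells, where $c_1=20/(\alpha\gamma)+2$.

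The ears form a $D$-regular bipartite multigraph between $\nu$ tail groups and $\nu$ head groups. Fix an $h$-regular spanning subgraph, and call its ears *candidates*. A *sample* is a perfect matching of this subgraph. By the van der Waerden permanent bound, proved by Egorychev and Falikman, there are at least $(h/e)^\nu$ samples.

*A fractional perfect matching.* Fix a sample with indicator $\xi$. For each of the $D\nu$ ears $a$, let $z_a$ equal $-1$ on its $M_0$-edges and $+1$ on its other edges. Put
$$z=-\kappa\sum_az_a,\qquad y=\frac{1-\eta}2(M_0+M_1)+\frac1q\sum_a\xi_az_a+u .$$
Here $u$ is supported on $C$, has degree $\kappa-\xi_a/q$ at each end of each ear $a$, and has degree zero elsewhere.

To construct $u$, note that the ends in a group have the same colour and that their prescribed degrees sum to zero. Alternating partial sums realise these degrees on the arc spanned by the group, with entries of absolute value at most $1/q$. Each edge lies in at most four such arcs. Thus $y\ge\frac13(M_0+M_1)$.

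The vector $x=y+z+(\eta/d)\mathbf 1$ has degree one everywhere. We check the condition in Lemma 15(a). By the choice of $\ell$, we may assume that the odd set $U$ has fewer than $\ell$ vertices. If $(M_0+M_1)(\delta(U))\ge4$, the condition holds. There are two other possibilities.

- The cut contains one edge of $M_0\cap M_1$ and no edge of $C$. Then $U$ avoids $C$. This edge has $y$-weight $1-\eta$, less $1/q$ if it lies on a sampled ear. In the latter case the ear crosses the cut again and makes up the loss.
- The cut contains two edges of $C$ and no edge of $M_0\cap M_1$. Then $U$ meets $C$ in an arc of odd order. Take the alternating sum of the degree equations along this arc. Its two boundary edges have total $y$-weight $1-\eta+\sum_a\pm(\kappa-\xi_a/q)$, summed over the ears that end on it. Each such ear has its other end outside $U$, so it crosses the cut in an edge of weight $\xi_a/q$. Therefore $y(\delta(U))\ge1-\eta-\kappa|\delta(U)|$.

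So there is a random perfect matching $M'$ with mean $x$.

*Choosing $M'$.* Call an edge *stray* if it lies neither in $M_0\cup M_1$ nor on a sampled ear. A vertex is covered by a stray edge of $M'$ with probability at most $\eta$.

Call a sampled ear *clean* if its first edge is in $M'$ and no stray edge of $M'$ meets the ear or its two cells. Then $M'$ contains all edges of the ear outside $M_0$, and matches the other vertices of both cells along $C$.

Let $I$ be the set of clean ears. Let $J$ be the set of candidates outside $I$ whose interiors are not matched as in $M_0$. By the choice of $\gamma$,
$$\mathbb E|I|\ge(1/q-\theta)\nu,\qquad\mathbb E|J|\le\theta\nu,\qquad\Pr(g\notin M')\le\theta .$$
Since $|I|\le\nu$, we have $|I|\ge\nu/(4q)$ with probability at least $1/(4q)$. By Markov's inequality, we can therefore fix $M'$ with
$$g\in M',\qquad|I|\ge\frac\nu{4q},\qquad|J|\le\frac\nu{8q}.$$

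*Counting.* Let $\mathcal S$ be the set of cells met by $I$. Let $F(\mathcal S,J)$ be the graph on $\mathcal S$ whose edges are the candidates outside $J$ with both cells in $\mathcal S$. It is bipartite, it is simple because the ears are scattered, and $I$ is a perfect matching of it.

It is also a weak minor of $H_n-V(g)$. As the branch set of a cell, take its longest subpath whose ends have the cell's colour. Add the interiors of those edges of $F(\mathcal S,J)$ that have their tail in the cell. The matching $M'$ matches the complement of these sets.

There are at most $2^{c_1\nu}(8eqh)^{\nu/(8q)}$ possible pairs $(\mathcal S,J)$. Each pair that occurs allows at most $c_0^\nu$ sets $I$. Each $I$ lies in at most $h^{\nu-\nu/(4q)}$ samples. Hence
$$(h/e)^\nu\le(2^{c_1}c_0)^\nu\,(8eqh)^{\nu/(8q)}\,h^{\nu-\nu/(4q)}.$$
The constants $c_0,c_1$ do not depend on $D$, so this fails for large $D$. ∎

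## 8. Proof of Theorem 12

Root $H_n$ uniformly at random, and pass to a subsequence along which $(H_n,M)$ has a local weak limit $(\Gamma,M)$. Almost surely, $\Gamma$ is infinite and satisfies Lemma 14.

By passing to further subsequences we may carry other decorations to the limit. A *limit pair* $(M_0,M_1)$ is the limit of two possibly random perfect matchings of $H_n$. A diagonal argument shows that weak limits of limit pairs are limit pairs. By (T2), we may also add a random perfect matching $N$ that contains each edge with probability $1/d$, conditionally on the other decorations.

These limits are unimodular, also after conditioning on an event that does not depend on the root. We use two standard facts [2, Sections 2 and 8].

- **Mass transport.** If each vertex sends bounded total mass by an isomorphism-invariant rule, then almost surely no vertex receives infinite mass.
- **Hyperfiniteness.** Suppose that, for every $\varepsilon>0$, one can invariantly delete a random edge set that meets the root with probability less than $\varepsilon$ and leaves only finite components. Then $\Gamma$ almost surely has at most two ends.

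**Claim 1.** For every limit pair, $M_0\triangle M_1$ almost surely has finitely many lines.

*Proof.* By Lemma 15(b), we may assume that both finite matchings contain $g$. Switch away the cycles whose length is below a threshold tending slowly to infinity. This does not change the lines of the limit. Use these lines as tracks, with perfect matching $M_0$.

First, almost surely, two distinct lines joined by an ear of length at most $b$ are joined by infinitely many such ears. Otherwise there are $b,m$ such that, with positive probability, the root is an end of such an ear between two lines joined by at most $m$ of them. Local convergence and a greedy selection then give, for every $\ell$ and large $n$, an $\ell$-scattered family of $\alpha n$ ears of length at most $b$. Here $\alpha>0$ is independent of $\ell$, because each ear conflicts with boundedly many others. This contradicts Lemma 16.

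It follows that if an $(a,a')$-connector exists, then such connectors of bounded length occur arbitrarily far out in both tails of its first line. Indeed, the connector contains an ear, so there are infinitely many ears of bounded length between the two lines. If the starting points of the bounded connectors had an extreme member, all these ears could send mass to it.

Now condition on there being infinitely many lines. Form a digraph on their directions, with an arc whenever a connector exists. We show that every direction reaches infinitely many lines.

Otherwise the digraph has a finite strong component with no outgoing arc. Mark each such component independently with probability $1/2$. Let $A$ be the union of $\operatorname{Reach}(a)$ over all directions $a$ in marked components. By Lemma 10(a), $A$ meets only lines that have a marked direction. So with positive probability $\emptyset\ne A\ne V(\Gamma)$.

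By Lemma 10(b), no cycle of $M_0\triangle N$ crosses $\delta(A)$, and each line of $M_0\triangle N$ crosses it at most twice. By mass transport, no such line crosses it at all. Since $A$ is $M_0$-closed, $N\cap\delta(A)=\emptyset$ almost surely. But each edge lies in $N$ with probability $1/d$. So $\delta(A)=\emptyset$, a contradiction.

Hence there are directed walks that visit arbitrarily many lines. Split the lines of one such walk into rays, and form $\mathcal T$ as in Lemma 11. Each arc of the walk has connectors starting arbitrarily far out in either ray of its first line. Lemma 10(a) turns a sufficiently distant one into a walk in $\mathcal T$.

So the whole walk lifts to $\mathcal T$. Lemma 11 now contradicts Lemma 14(a). ∎

**Claim 2.** Almost surely, $\Gamma$ has at most two ends.

*Proof.* Suppose that the event $\mathcal E$ of having at least three ends has positive probability.

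On $\mathcal E$, no limit pair has a line. Otherwise choose one of its finitely many lines uniformly. Assign every vertex to a nearest vertex of this line, breaking ties at random. By mass transport, the resulting classes are finite. Cut each edge of the line independently with small probability, and merge the classes along each remaining segment. This gives finite parts that rarely separate the root from a neighbour. So $\Gamma$ is hyperfinite on this event, a contradiction.

Apply this to the pair $(M,N)$. On $\mathcal E$, every edge of $\Gamma$ then lies on a finite $M$-alternating cycle.

Fix $s$, and call an alternating cycle *short* if its length is at most $s$. An *$\ell$-chain* is the union of $\ell$ short cycles that induce a path in the intersection graph of short cycles. A chain is matching covered. By (T3), it has a conformal even cycle meeting its first and last members. This cycle meets every member and has length at least $\ell/2$.

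Choose a maximal family of disjoint $\ell$-chains in $H_n$, and let $A_\ell$ be the limit of their union. The long cycles just found, one in each chain, form the symmetric difference of two perfect matchings.

The probability that $\mathcal E$ holds and the root is within distance $s$ of $A_\ell$ tends to zero as $\ell\to\infty$. Otherwise a weak limit of these pairs would have a line on $\mathcal E$. Passing to the limit on $\mathcal E$ is valid because the law of $\Gamma$ is fixed, so $\mathcal E$ can be approximated uniformly by local events.

Keep only the edges that lie on short cycles avoiding $A_\ell$. By maximality and bounded degree, all components are finite. On $\mathcal E$, the root rarely meets a deleted edge if first $s$ and then $\ell$ is large. So $\Gamma$ is hyperfinite on $\mathcal E$, again a contradiction. ∎

**Completion of the proof.** Fix a typical $(\Gamma,M)$. By Claim 1 there is $\ell$ such that $M\triangle N$ has at most $\ell$ lines with conditional probability at least $1-1/(2d)$. Consequently:

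> For every finite edge set $F$, some perfect matching $N^*$ contains at least $|F|/(2d)$ edges of $F$, and $M\triangle N^*$ has at most $\ell$ lines.

Take $k$ from Lemma 11. By Lemma 14(b), some perfect matching $N_1$ has $k$ disjoint alternating lines. If $N_1\triangle M$ has infinitely many lines, replace $N_1$ by $M$ and use $k$ of those lines. So we may assume that $N_1\triangle M$ has a finite number $\ell'$ of lines.

For every finite $F$, there is then a matching $N'$ that differs from $N_1$ in finitely many edges, misses at most $2\ell+2\ell'$ vertices, and contains at least $|F|/(2d)$ edges of $F$. To construct it, first switch $M$ along finitely many cycles and at most $\ell$ finite paths of $M\triangle N^*$, so as to include $N^*\cap F$. In the same way, modify $N_1$ to agree with $M$ on $V(F)$ and on all vertices involved in those switches. Then perform the switches on the modified $N_1$.

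Split the $k$ lines into rays and form $\mathcal T$. Choose a finite $N_1$-closed set $K$ that meets each ray in an initial segment and meets every connector whose pair of directions is not an arc of $\mathcal T$. For a direction $a$, form $\operatorname{Reach}(a)$ in $\Gamma-K$.

Let $F$ be a finite set of boundary edges of $\operatorname{Reach}(a)$ in $\Gamma-K$, and take $N'$ as above. After deleting $K$, the difference $N_1\triangle N'$ consists of cycles and at most $\ell+\ell'+|K|$ paths. By Lemma 10(b),
$$\frac{|F|}{2d}\le2(\ell+\ell'+|K|).$$
Thus $\operatorname{Reach}(a)$ has finite boundary. It contains a tail of its own ray, and hence a tail of every ray in the same end. By Lemma 10(a), every such ray is reachable from $a$ in $\mathcal T$.

By Claim 2, at least $k$ of the $2k$ rays lie in one end. From either direction of any of them we can reach each of the others, so a directed walk visits them all. Lemma 11 contradicts Lemma 14(a). This proves Theorem 12, and hence Theorem 4. ∎

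## 9. The two obstructions

The next lemma is a form of a known result on three edges at a vertex of a matching covered graph (see [17]). We include a proof.

**Lemma 17.** Let $p_0,p_1,p_2$ be vertices of a graph $Q$, not necessarily distinct, such that each $Q-p_i$ has a perfect matching. Then $Q$ has a conformal subgraph of one of these types:

- a *tripod*: three paths of even length from one centre to the $p_i$, otherwise disjoint;
- a *triangle*: a cycle divided into three odd arcs, with disjoint paths of even length from the division points to the $p_i$, otherwise avoiding the cycle.

Paths of length zero are allowed.

*Proof.* Grow an alternating tree from $p_0$, using a perfect matching of $Q-p_0$. If no blossom occurs, the tree paths to $p_1,p_2$ form a tripod. Otherwise shrink the odd cycle $Z$ of a blossom. This preserves the hypothesis, by Edmonds' blossom lemma applied with a pendant vertex at $p_i$.

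Apply induction and expand $Z$. When counting degrees, include one external edge at each $p_i$. If the shrunken vertex is unused, extend the complementary matching through $Z$. If it has degree two, use the even arc of $Z$ between its attachments.

If it has degree three, its attachments divide $Z$ into three arcs. If exactly one is odd, discard that arc, which preserves the type. If all are odd, a tripod becomes a triangle.

It remains to consider three odd arcs when the shrunken vertex was a corner of a triangle. Discard the opposite arc of the old triangle and the arc of $Z$ between its other two arcs. This leaves a tripod. In every case, the interiors of the discarded arcs have perfect matchings. ∎

**Proof of Theorem 1.** By (T1), choose $t$ such that $B$ is a matching minor of $\boxplus_t$.

We use the cylindrical matching grid $CG_K$ of [9]. It consists of cycles $v^i_1\dots v^i_{4K}$ for $1\le i\le K$, with further edges $v^i_jv^{i+1}_{j+1}$ for $j\equiv1\pmod4$ and $v^i_jv^{i-1}_{j+1}$ for $j\equiv3\pmod4$. Colour $v^i_j$ black for odd $j$, and match it to $v^i_{j+1}$. Orient the cycles so that matching edges run from white to black. The further edges lie on alternating *down columns* and *up columns*, each of which crosses every cycle in one matching edge.

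This graph is planar, bipartite and matching covered. By (T1) and Theorem 4, it is a weak minor of every $G$ of sufficiently large width.

Use Lemma 17 to give each degree-three vertex of $CG_K$ a type, tripod or triangle. For large $K$, the bipartite Ramsey theorem gives $2t$ interior cycles and many down columns at whose crossings the type depends only on the colour.

Build a scaffold $\Sigma$ with its rows on these cycles and each rung on its own selected column. Place it in a sector that leaves $t$ up columns free.

We check that $\Sigma$ is conformal. Deleting it exposes one white vertex before each of its first $t$ rows and one black vertex after each other row. For $0\le i<t$, go forwards from the exposed vertex of row $t+i$ to the $(i+1)$st free up column. Follow that column to row $i$, and continue to the exposed vertex there. These are disjoint augmenting paths, which proves conformality.

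Now $B$ is a weak minor of the bipartite graph $\Sigma$. By Lemma 17, $\Sigma$ contains a conformal bisubdivision of $B$. A reflection of $\boxplus_t$ exchanges its colours, so we may prescribe the colour of the branch vertices in the specified class of $B$.

Lift this bisubdivision to $G$. At a vertex of degree two, the symmetric difference of two near-perfect matchings of its branch set supplies a conformal even path. At a branch vertex, use the chosen tripod or triangle.

If neither colour has triangle type, we obtain a conformal bisubdivision of $B$. If exactly one does, we obtain one of $B^\triangle$. If both do, choose a perfect matching of $B$, and discard from each triangle the arc opposite its matching edge. This leaves a conformal bisubdivision of $B$. ∎

**Proof of Corollary 2.** A graph is a matching minor of every graph that contains a conformal bisubdivision of it. So Theorem 1 gives one direction.

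For the other, $B$ and $B^\triangle$ are bridgeless and cubic, and hence are 3-graphs. By (T2), the porosity of a set in either graph is at least a third of the size of its cut. Their widths therefore tend to infinity with the treewidth of $B$. Patterns have unbounded treewidth, as the duals of barycentric subdivisions of plane triangulations show. ∎

**Proof of Proposition 3.** We have just shown that the widths are unbounded. Let $\Theta$ be the graph with two vertices and three parallel edges. The $4\times4$ grid contains a conformal bisubdivision of $\Theta$, and this property survives undoing a bicontraction. So it suffices to show that $B^\triangle$ contains none. Graphs without such a subgraph are characterised in [12]; for our graphs there is a short direct argument.

The vertices not replaced by triangles are pairwise nonadjacent, and there are as many of them as there are triangles. Hence every perfect matching contains exactly one edge leaving each triangle, together with the opposite edge of that triangle.

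Suppose that $Q$ is a conformal bisubdivision of $\Theta$. Extend its three perfect matchings by a common matching of the complement. The edges of $Q$ are exactly those that belong to some but not all of the three extensions.

At no triangle can the extensions use three different leaving edges, since the bipartite graph $Q$ would then contain the triangle. If they all use the same leaving edge, $Q$ avoids the triangle. If they use two, $Q$ passes through it along a path of length four between unreplaced vertices, whose inner vertices have degree two in $Q$.

So both branch vertices of $Q$ are unreplaced vertices, and the paths between them have even length. This contradicts the definition of a bisubdivision. ∎
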